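\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{A nearly quadratic lower bound for depth-two representations of sparse reachability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rectifier network for an $n\times n$ Boolean matrix $A$ is a directed acyclic graph in which input $u$ reaches output $v$ exactly when $A(u,v)=1$. Networks of depth two correspond to biclique covers, and to two-hop reachability labelings with arbitrary hubs. We show that some matrices have networks with $O(n)$ edges but need $n^2/2^{O((\log n)^{2/3}\log\log n)}$ edges in depth two. The largest ratio between the two sizes is therefore $n^{1-o(1)}$, while the previous bounds were $\Omega(\sqrt{n/\log n})$ and $O(n/\log n)$. We also give explicit matrices with ratio $n^{1-\varepsilon}$, and we extend Hesse's nearly quadratic lower bound for shortcuts to shortcuts with pairwise nonadjacent Steiner vertices.
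\end{abstract}

\section{Introduction}

Let $A$ be an $n\times n$ Boolean matrix. A \emph{rectifier network}, or \emph{OR-circuit}, for $A$ is a directed acyclic graph (dag) with one source for each row and one sink for each column, such that source $u$ reaches sink $v$ iff $A(u,v)=1$. Its \emph{size} is the number of edges, and its \emph{depth} is the largest number of edges on a source-to-sink path. Let $\OR(A)$ be the minimum size of a network for $A$, and let $\OR_2(A)$ be the minimum size in depth at most two. We study how large the ratio $\OR_2(A)/\OR(A)$ can be.

A \emph{biclique} of $A$ is an all-ones submatrix $U\times V$, and its \emph{weight} is $|U|+|V|$. Let $\cov(A)$ be the minimum total weight of a family of bicliques covering all ones of $A$. This equals $\OR_2(A)$ up to a factor of two. A cover is the same thing as a \emph{two-hop labeling}: every row and every column receives a set of \emph{hubs}, and $A(u,v)=1$ iff the sets of $u$ and $v$ intersect. So we are asking how long such labels must be when $A$ is the reachability matrix of a sparse dag.

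Rectifier networks were introduced by Lupanov \cite{lup}. He proved that $\OR_2(A)=O(n^2/\log n)$ for every $A$, and it follows that the ratio is $O(n/\log n)$. Gaps between depths are among the questions treated in the monograph of Jukna and Sergeev \cite{js}. The largest ratio we know of comes from the Kronecker product arguments described there. Take a random matrix $M$ of order $\ell\approx\sqrt{n\log n}$ and replace every entry by a constant block of order $n/\ell$. The result has a network of size $O(n)$. It also contains $n/\ell$ copies of $M$ on disjoint rows and columns, each of which needs weight $\Omega(n)$. The ratio is thus $\Omega(\sqrt{n/\log n})$. For the disjointness matrix, which has a network of size $O(n\log n)$, the depth-two size is about $n^{1.17}$ \cite{cils}. A Kronecker product of two matrices of order $\sqrt n$ always has a depth-two network of size $2n^{3/2}$.

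The exponent $3/2$ also appears in the work on labelings. Cohen et al.\ \cite{chkz} introduced two-hop labelings whose hubs are vertices of the graph, and conjectured that total size about $n\sqrt m$ suffices for $n$ vertices and $m$ edges. With hubs restricted in this way the bound fails. Indeed, Hesse \cite{hesse}, answering Thorup \cite{thorup}, constructed graphs with $n^{1+\varepsilon}$ edges that need $n^{2-\varepsilon}$ shortcut edges to obtain a small diameter. Kosowski, Uzna\'nski and Zuzic \cite{kuz} proved a nearly quadratic bound for distance labels with such hubs. These proofs use the fact that a hub must lie on the unique path between the two vertices. An arbitrary hub, that is, a \emph{Steiner vertex}, lies on no path of the graph. Recently Bernstein et al.\ \cite{revive} showed that Steiner vertices defeat the known lower bound constructions for shortcuts. They also ruled out almost linear size when paths contain only few consecutive Steiner vertices.

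Our results, all unconditional, are the following.
\begin{itemize}
\item There are matrices with $\OR(A)=O(n)$ and $\OR_2(A)=n^{2-o(1)}$ (Theorem~\ref{thm:main}). This determines the exponent of the largest ratio. In particular, some dags of bounded degree need two-hop labels of average size $n^{1-o(1)}$, whatever the hubs are.
\item For each $\varepsilon>0$ there are explicit matrices with networks of size $O(n\log n)$ and depth $O(\log n)$, for which $\OR_2(A)\ge n^{2-\varepsilon}$ (Theorem~\ref{thm:explicit}).
\item Hesse's bound of $n^{2-\varepsilon}$ edges, for polynomially small diameter, remains valid when any number of pairwise nonadjacent Steiner vertices may be added (Theorem~\ref{thm:short}).
\end{itemize}

Our graphs use two known ingredients. Paths are forced to be straight by strict convexity, an idea going back to Behrend \cite{behrend}. The graph is kept sparse by moving only a few blocks of coordinates in each step, as in Hesse's product construction \cite{hesse}. What we add is that each step couples two blocks through a random table, and that many different pairs of blocks are coupled. The whole graph contains too little randomness for a direct union bound over its bicliques. However, the projection of a biclique onto two coupled blocks is small enough for such a bound, and the bounds for the projections can be combined.

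Section 2 contains the notation and the lemmas on a single pair of blocks. Section 3 gives the construction and the bounds for depth two. Shortcuts are treated in Section 4, and Section 5 lists what remains open.

\section{Preliminaries}

We write $\log$ for the binary logarithm. For a dag $G$, let $\cov(G)$ be the cover weight of its reachability matrix.

\begin{lemma}\label{lem:cov}
$\OR_2(A)\le\cov(A)\le 2\,\OR_2(A)$. If $A'$ is a submatrix of $A$, then $\cov(A')\le\cov(A)$.
\end{lemma}
\begin{proof}
A cover gives a network with one middle vertex for each biclique. Conversely, a middle vertex gives a biclique whose weight is its degree, and a direct edge gives a biclique of weight two. For the last claim, restrict every biclique to $A'$.
\end{proof}

An undirected graph is \emph{$s$-joined} if it has an edge between any two disjoint vertex sets that both have more than $s$ vertices. A complete graph is $0$-joined.

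The construction depends on a graph $\Gamma$ and on integers $\rho,d\ge1$ and $r,p\ge2$, all of which are chosen later. The graph $\Gamma$ is simple and $s$-joined, has vertex set $\{1,\dots,c\}$ and $q$ edges, and all its degrees are between $1$ and $\Delta$. Put
\[
K=\rho\Delta,\qquad T=\rho q,\qquad Z=(\Z_{Kr})^d\times\Z_{Kdr^2}.
\]
The set of \emph{directions} is
\[
\Pi=\{(x,\|x\|^2)\mid x\in\{0,\dots,r-1\}^d\}\subseteq Z,
\]
where $\|\cdot\|$ is the Euclidean norm. Finally, let
\[
P=|\Pi|=r^d,\qquad N=|Z|=K^{d+1}d\,r^{d+2},\qquad k=\lceil 8p\ln(pN)\rceil .
\]

\begin{lemma}\label{lem:convex}
Let $1\le h\le K$ and $\delta,\delta_1,\dots,\delta_h\in\Pi$. If $\delta_1+\dots+\delta_h=h\delta$ in $Z$, then $\delta_i=\delta$ for all $i$.
\end{lemma}
\begin{proof}
Write $\delta=(x,\|x\|^2)$ and $\delta_i=(x_i,\|x_i\|^2)$. Computed over the integers, every coordinate of either side is nonnegative and smaller than its modulus. So $\sum_i x_i=hx$ and $\sum_i\|x_i\|^2=h\|x\|^2$ hold over the integers. Then
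\[
\sum_i\|x_i-x\|^2=h\|x\|^2-2\langle hx,x\rangle+h\|x\|^2=0. \qedhere
\]
\end{proof}

A \emph{move} is a tuple $\mu=(z,z',\delta,\delta')\in Z^2\times\Pi^2$. It describes two blocks which stand at $z,z'$ and advance by $\delta,\delta'$. An \emph{offset} is a tuple $\theta=(\alpha,\alpha',\beta,\beta')$ of integers with $0\le\alpha,\alpha'<K$ and $1\le\beta,\beta'\le K$. With respect to $\theta$, the \emph{tail} and the \emph{head} of $\mu$ are
\[
(z-\alpha\delta,\ z'-\alpha'\delta')\qquad\text{and}\qquad(z+\beta\delta,\ z'+\beta'\delta').
\]
For $X,Y\subseteq Z^2$, let $M_\theta(X,Y)$ be the set of moves with tail in $X$ and head in $Y$.

\begin{lemma}\label{lem:color}
The moves have a coloring $\chi$ with $p$ colors such that, for all $\theta$, $X$ and $Y$, if some color does not occur on $M_\theta(X,Y)$, then
\[
|M_\theta(X,Y)|\le k(|X|+|Y|).
\]
\end{lemma}
\begin{proof}
Color the moves independently and uniformly at random. Fix $\theta$, a color, and sets $X,Y$ with $|M_\theta(X,Y)|>kh$, where $h=|X|+|Y|$. Both sets are nonempty, so $h\ge2$. The color is missing from $M_\theta(X,Y)$ with probability at most $(1-1/p)^{kh}\le(pN)^{-8h}$.

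There are $K^4\le N^4$ offsets, $p$ colors, and at most $(2N^2)^h\le(pN)^{2h}$ pairs $(X,Y)$ of total size $h$. Hence the coloring fails with probability at most
\[
pN^4\sum_{h\ge2}(pN)^{-6h}\le 2pN^4(pN)^{-12}<1. \qedhere
\]
\end{proof}

From now on $\chi$ is such a coloring. In the next corollary, $X$ and $Y$ are regarded as subsets of two disjoint copies of $Z^2$.

\begin{corollary}\label{cor:assign}
If some color does not occur on $M_\theta(X,Y)$, then each move of $M_\theta(X,Y)$ can be assigned to its tail or to its head so that every element of $X$ and of $Y$ receives at most $k$ moves.
\end{corollary}
\begin{proof}
Let $F\subseteq M_\theta(X,Y)$, and let $X'$ and $Y'$ be the sets of its tails and heads. The same color is missing from $M_\theta(X',Y')$, which contains $F$. Thus $|F|\le k(|X'|+|Y'|)$ by Lemma~\ref{lem:color}. This is Hall's condition for matching the moves into $k$ copies of each element.
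\end{proof}

\section{Depth-two networks}

We first describe the vertices of our dag and a family of vertex sequences, called lines. We then choose the edges so that many lines become paths, and show that a biclique can join the ends of only few lines.

\subsection{Lines and critical pairs}

The dag has layers $L_0,\dots,L_T$, each a copy of $Z^c$. The $c$ components of a vertex are its \emph{blocks}. Edges go only from $L_{t-1}$ to $L_t$, and we call this transition \emph{step} $t$.

List the edges of $\Gamma$ in some order and repeat the list $\rho$ times. Let $\{i_t,j_t\}$, with $i_t<j_t$, be the $t$-th entry. Step $t$ \emph{involves} blocks $i_t$ and $j_t$ and leaves the other blocks unchanged. Let $h_j(t)$ be the number of steps among $1,\dots,t$ that involve block $j$, so that $h_j(t)\le K$. Any $q$ consecutive steps contain every edge of $\Gamma$, and hence involve every block.

For $w\in Z^c$ and $(\delta_1,\dots,\delta_c)\in\Pi^c$, the \emph{line} with start $w$ and directions $\delta_1,\dots,\delta_c$ is the sequence of vertices $w^t\in L_t$ given by
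\[
w^t_j=w_j+h_j(t)\,\delta_j\qquad(0\le t\le T,\ 1\le j\le c).
\]
Its \emph{move at step $t$} is $(w^{t-1}_{i_t},w^{t-1}_{j_t},\delta_{i_t},\delta_{j_t})$. There are $(NP)^c$ lines. A line is determined by its directions and any one of its vertices.

A pair $(u,v)\in L_a\times L_b$ is \emph{critical} if $b-a\ge q$ and some line contains both $u$ and $v$. This definition does not depend on the edges.

\begin{lemma}\label{lem:unique}
A critical pair lies on exactly one line.
\end{lemma}
\begin{proof}
Suppose that it lies on lines with directions $(\delta_j)$ and $(\delta'_j)$. For each $j$ we have $h\delta_j=v_j-u_j=h\delta'_j$, where $h=h_j(b)-h_j(a)$ is between $1$ and $K$. Lemma~\ref{lem:convex} gives $\delta_j=\delta'_j$.
\end{proof}

\subsection{The construction}

In each step one color is forbidden, and all moves of the other colors produce edges.

\begin{tabbing}
\hspace*{1.6em}\=\hspace*{1.4em}\=\hspace*{1.4em}\=\kill
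{\bf Algorithm} Build\\
{\bf Input:} The parameters of Section 2 and the coloring $\chi$.\\
{\bf Output:} A dag $G$ and a set $\cL$ of lines.\\
{\bf 1:}\>create the layers $L_0,\dots,L_T$; $\cL\leftarrow$ the set of all lines;\\
{\bf 2:}\>for $t\leftarrow1$ to $T$ do\\
{\bf 3:}\>\>let $\gamma_t$ be a color that the fewest lines of $\cL$ have on their move at step $t$;\\
{\bf 4:}\>\>delete from $\cL$ the lines whose move at step $t$ has color $\gamma_t$;\\
{\bf 5:}\>\>for all $z\in L_{t-1}$ and $\delta,\delta'\in\Pi$ with $\chi(z_{i_t},z_{j_t},\delta,\delta')\ne\gamma_t$ do\\
{\bf 6:}\>\>\>add an edge from $z$ to the vertex of $L_t$ obtained from $z$\\
\>\>\>by adding $\delta$ to block $i_t$ and $\delta'$ to block $j_t$;\\
{\bf 7:}\>output $G$ and $\cL$.
\end{tabbing}

An edge created at line 6 determines the tuple $(z_{i_t},z_{j_t},\delta,\delta')$, which we call the move of the edge. From here on, $G$ and $\cL$ denote the output.

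\subsection{Correctness and size}

\begin{lemma}\label{lem:size}
The dag $G$ has $(T+1)N^c$ vertices and at most $TN^cP^2$ edges, and its in-degrees and out-degrees are at most $P^2$. Every line of $\cL$ is a path of $G$, and
\[
|\cL|\ge(1-1/p)^T P^{2c}.
\]
\end{lemma}
\begin{proof}
An edge is determined by either endpoint together with $\delta$ and $\delta'$, which gives the first statement. A line that is never deleted has no move of a forbidden color, so it is a path. Each iteration deletes at most a fraction $1/p$ of the remaining lines, and initially there are $(NP)^c\ge P^{2c}$ of them.
\end{proof}

The next lemma concerns a single block. It assumes nothing about the other blocks, and this is what will allow us to project.

\begin{lemma}\label{lem:straight}
Let $Q$ be a path of $G$ from $u\in L_a$ to $v\in L_b$. Let $j$ be a block with $h=h_j(b)-h_j(a)\ge1$, and suppose that $v_j-u_j=h\delta$ for some $\delta\in\Pi$. Then $Q$ adds $\delta$ to block $j$ in every step that involves $j$. In particular, if $(u,v)$ is critical, then $Q$ follows the line through $u$ and $v$.
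\end{lemma}
\begin{proof}
The path adds $h$ directions to block $j$, and their sum is $h\delta$. Apply Lemma~\ref{lem:convex}. If $(u,v)$ is critical, this argument applies to every block.
\end{proof}

Define
\[
B=(2\Delta k)^c P^s .
\]

\begin{lemma}\label{lem:main}
Let $b-a\ge q$, $U\subseteq L_a$ and $V\subseteq L_b$. If every vertex of $U$ reaches every vertex of $V$, then $U\times V$ contains at most $B(|U|+|V|)$ critical pairs.
\end{lemma}
\begin{proof}
We first treat each edge $e=\{i,j\}$ of $\Gamma$, $i<j$, separately. Fix a step $t$ with $a<t\le b$ and $\{i_t,j_t\}=e$. Let $\theta=(\alpha,\alpha',\beta,\beta')$, where
\begin{align*}
\alpha&=h_i(t-1)-h_i(a), & \beta&=h_i(b)-h_i(t-1),\\
\alpha'&=h_j(t-1)-h_j(a), & \beta'&=h_j(b)-h_j(t-1).
\end{align*}
This is an offset because step $t$ involves both blocks. Put
\[
X_e=\{(u_i,u_j)\mid u\in U\},\qquad Y_e=\{(v_i,v_j)\mid v\in V\},\qquad M_e=M_\theta(X_e,Y_e).
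\]

We claim that color $\gamma_t$ does not occur on $M_e$. Let $\mu=(z,z',\delta,\delta')\in M_e$. Choose $u\in U$ such that $(u_i,u_j)$ is the tail of $\mu$, and $v\in V$ such that $(v_i,v_j)$ is its head. The pair $(u,v)$ need not be critical, but by assumption there is a path $Q$ from $u$ to $v$. We have
\[
v_i-u_i=(\alpha+\beta)\delta,\qquad \alpha+\beta=h_i(b)-h_i(a).
\]
By Lemma~\ref{lem:straight}, $Q$ adds $\delta$ whenever it moves block $i$. Thus block $i$ equals $u_i+\alpha\delta=z$ just before step $t$. The same reasoning applies to block $j$, with $z'$ and $\delta'$. So $\mu$ is the move of the edge of $Q$ at step $t$, and $\chi(\mu)\ne\gamma_t$. This proves the claim.

By Corollary~\ref{cor:assign}, we can fix an assignment of the moves of $M_e$ to their tails or heads in which every element of $X_e$ and $Y_e$ receives at most $k$ moves. We do this for every edge $e$ of $\Gamma$.

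Now let $(u,v)\in U\times V$ be critical, and let $\delta_1,\dots,\delta_c$ be the directions of its line. For $e=\{i,j\}$, let $\mu_e$ be the move of this line at the step fixed for $e$. Its tail is $(u_i,u_j)$ and its head is $(v_i,v_j)$, so $\mu_e\in M_e$. Call $e$ a \emph{tail edge} if $\mu_e$ is assigned to its tail, and a \emph{head edge} otherwise. Let $I$ be the set of blocks incident with no tail edge, and let $J$ be the set of blocks incident with no head edge.

The sets $I$ and $J$ are disjoint because $\Gamma$ has no isolated vertex. No edge joins them, since such an edge would be neither a tail edge nor a head edge. As $\Gamma$ is $s$-joined, we get $|I|\le s$ or $|J|\le s$. We charge the pair to $u$ in the first case and to $v$ otherwise.

It remains to count the pairs charged to a fixed $u\in U$. For a block $i$, consider all edges $e$ of $\Gamma$ at $i$ and all moves of $M_e$ assigned to the projection of $u$ in $X_e$. Let $C_i\subseteq\Pi$ be the set of directions by which these moves advance block $i$. Then $|C_i|\le\Delta k$, and $C_i$ does not depend on $v$. For a pair charged to $u$, we have $\delta_i\in C_i$ for every $i\notin I$, because $i$ is incident with a tail edge.

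There are at most $2^c$ choices of $I$, at most $P^s$ choices of the directions in $I$, and at most $(\Delta k)^c$ choices of the other directions. Together with $u$, the directions determine $v$. So at most $B$ pairs are charged to $u$. The same count with heads in place of tails shows that at most $B$ pairs are charged to each $v\in V$.
\end{proof}

Let $A_G$ be the reachability matrix from $L_0$ to $L_T$. It has order $N^c$, and $G$ is a network of depth at most $T$ for it.

\begin{lemma}\label{lem:bound}
$\displaystyle \cov(A_G)\ \ge\ \frac{|\cL|}{B}\ \ge\ \frac{(1-1/p)^T P^{2c-s}}{(2\Delta k)^c}$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:unique} and \ref{lem:size}, the ends of the lines of $\cL$ are $|\cL|$ distinct critical pairs, and all of them are ones of $A_G$. By Lemma~\ref{lem:main}, a biclique of weight $W$ covers at most $BW$ of them.
\end{proof}

Choosing a complete graph for $\Gamma$ gives our main result.

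\begin{theorem}\label{thm:main}
For all sufficiently large $n$ there is an $n\times n$ Boolean matrix $A$ with $\OR(A)\le n$ and
\[
\OR_2(A)\ \ge\ n^2\big/2^{O((\log n)^{2/3}\log\log n)} .
\]
The same lower bound holds for $\cov(G')$, for some $n$-vertex dag $G'$ whose in-degrees and out-degrees are at most two.
\end{theorem}
\begin{proof}
Let $\Gamma$ be the complete graph on $c\ge3$ vertices, so that $s=0$ and $\Delta=c-1$. Take $\rho=1$, $p=2$, $d=c$ and $r=2^c$. Then
\[
T=\binom c2,\qquad P=2^{c^2},\qquad N=2^{c^2+O(c\log c)},\qquad k=O(c^2).
\]
Lemma~\ref{lem:bound} gives $\cov(A_G)\ge 2^{2c^3-O(c^2)}$.

Replace the edges entering each vertex by a binary in-tree, and the edges leaving it by a binary out-tree. This makes all in-degrees and out-degrees at most two and preserves reachability between the original vertices. Let $f(c)$ be the number of vertices plus the number of edges of the resulting dag. By Lemma~\ref{lem:size},
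\[
2^{c^3}\le f(c)\le 2^{c^3+O(c^2\log c)} .
\]
Given $n$, take the largest $c$ with $f(c)\le n$. Then $c\le(\log n)^{1/3}$. Since $n<f(c+1)$, we also have $\log n\le c^3+O(c^2\log c)$. Therefore
\[
\log\cov(A_G)\ \ge\ 2\log n-O\big((\log n)^{2/3}\log\log n\big).
\]
Obtain $G'$ by adding isolated vertices to the dag, and $A$ by adding zero rows and columns to $A_G$. Both bounds now follow from Lemma~\ref{lem:cov}.
\end{proof}

Another common way to store reachability is by \emph{interval lists} \cite{abj}. The vertices are numbered $1,\dots,n$ in some order, and each vertex stores intervals whose union is the set of numbers of the vertices it reaches.

\begin{corollary}\label{cor:label}
For the dags $G'$ of Theorem~\ref{thm:main}, every two-hop labeling with arbitrary hubs, and every system of interval lists, has average size $n^{1-o(1)}$ per vertex.
\end{corollary}
\begin{proof}
In a two-hop labeling each hub defines a biclique, and the total label size is the weight of the resulting cover. Next suppose that $S$ intervals are stored in total, and split each into $O(\log n)$ dyadic intervals. A dyadic interval defines a biclique, from the vertices that use it to the vertices whose numbers it contains. Every number lies in $O(\log n)$ dyadic intervals. So these bicliques form a cover of weight $O((S+n)\log n)$.
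\end{proof}

The coloring used in Theorem~\ref{thm:main} was only shown to exist. If $\Gamma$ is an expander, the blocks can have constant size, and the coloring can be found by exhaustive search.

\begin{theorem}\label{thm:explicit}
For every $\varepsilon>0$ there is an infinite family of $n\times n$ Boolean matrices $A$, constructible in deterministic time polynomial in $n$, with $\OR_2(A)\ge n^{2-\varepsilon}$. Each has a network of bounded degree, size $O(n\log n)$ and depth $O(\log n)$.
\end{theorem}
\begin{proof}
Fix an even $\Delta\ge10$ and an integer $d$ such that
\begin{equation}\label{eq:choice}
\Big(2-\frac3{\sqrt\Delta}\Big)\frac d{d+2}>2-\varepsilon .
\end{equation}
By a theorem of Alon \cite{alon}, for all sufficiently large $c$ one can construct, in deterministic polynomial time, a $\Delta$-regular graph on $c$ vertices whose nontrivial eigenvalues have absolute value at most $2\sqrt{\Delta-1}+1\le3\sqrt\Delta$. Let $\Gamma$ be its underlying simple graph. It is connected because $3\sqrt\Delta<\Delta$. If no edge joins two sets $I$ and $J$, the expander mixing lemma \cite{ac} gives $\Delta|I||J|/c\le3\sqrt\Delta\sqrt{|I||J|}$. So $\Gamma$ is $s$-joined for $s=\lfloor3c/\sqrt\Delta\rfloor$.

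Take $\rho=1$ and $p=2$, so that $T\le\Delta c/2$. Let $A=A_G$ and $n=N^c$. By Lemma~\ref{lem:bound},
\[
\frac{\log\cov(A)}{\log n}\ \ge\ \frac{(2-3/\sqrt\Delta)\log P-\Delta/2-\log(2\Delta k)}{\log N}.
\]
The right side does not depend on $c$. As $r\to\infty$ we have $\log P=d\log r$, $\log N=(d+2)\log r+O(1)$ and $k=O(\log r)$, so it tends to the left side of (\ref{eq:choice}). Fix $r$ so that it exceeds $2-\varepsilon$. Lemma~\ref{lem:cov} then gives $\OR_2(A)\ge n^{2-\varepsilon}$ for all large $c$.

Now $N$ and $P$ are constants and $c=\Theta(\log n)$, so Lemma~\ref{lem:size} gives the stated degree, size and depth. The coloring $\chi$ has constant size, and Algorithm Build examines at most $n^2$ lines. Hence $G$ and $A$ are computed in polynomial time.
\end{proof}

\section{Steiner shortcuts}

Let $G$ be a dag. A \emph{Steiner shortcut graph of diameter $D$} for $G$ is a digraph $H$ with $V(G)\subseteq V(H)$ such that, for all $u,v\in V(G)$, vertex $u$ reaches $v$ in $H$ iff it does in $G$, and in that case $H$ has a $uv$-path with at most $D$ edges. The vertices of $V(H)\setminus V(G)$ are the Steiner vertices.

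In this section no edge of $H$ joins two Steiner vertices. A path of $H$ may still use many Steiner vertices, alternating with vertices of $G$. To handle this we repeat the list of steps $D$ times.

\begin{lemma}\label{lem:short}
Let $G$ be the output of Algorithm Build with $\rho=D$. If $H$ is a Steiner shortcut graph of diameter $D$ for $G$ whose Steiner vertices are pairwise nonadjacent, then $H$ has at least $|\cL|/(TB)$ edges.
\end{lemma}
\begin{proof}
Take a line of $\cL$, with ends $u\in L_0$ and $v\in L_T$, and a simple $uv$-path of $H$ with at most $D$ edges. Let $u=w_0,w_1,\dots,w_h=v$ be the vertices of $G$ on this path, so that $h\le D$. Each of them reaches the next in $G$. They therefore lie on a $uv$-path of $G$, which by Lemma~\ref{lem:straight} is the line itself.

Since $T=Dq$, some consecutive vertices $w_{i-1},w_i$ are at least $q$ layers apart. They form a critical pair, which determines the line by Lemma~\ref{lem:unique}. In $H$ they are joined either by an edge or through a single Steiner vertex. We charge the line to that edge or vertex.

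An edge is charged at most once. Let $x$ be a Steiner vertex with in-neighbors $U$ and out-neighbors $V$. Both sets lie in $V(G)$, and every vertex of $U$ reaches every vertex of $V$ in $G$. By Lemma~\ref{lem:main}, the number of charges to $x$ is at most
\[
\sum_{0\le a\le b-q\le T-q}B\big(|U\cap L_a|+|V\cap L_b|\big)\ \le\ TB\,(|U|+|V|).
\]
Here $|U|+|V|$ is the number of edges at $x$, and no edge is incident with two Steiner vertices. Thus $|\cL|\le TB\,|E(H)|$.
\end{proof}

\begin{theorem}\label{thm:short}
For every $\varepsilon>0$ there are $\eta>0$ and infinitely many dags with $n$ vertices and at most $n^{1+\varepsilon}$ edges such that every Steiner shortcut graph of diameter $n^\eta$ with pairwise nonadjacent Steiner vertices has at least $n^{2-\varepsilon}$ edges.
\end{theorem}
\begin{proof}
Let $\Gamma$ be complete on a constant number $c\ge3$ of vertices, and let $D$ tend to infinity. Take $\rho=D$, $p=2T$, $d=c$ and $r=D^c$. With implied constants depending on $c$,
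\[
T=\Theta(D),\qquad P=D^{c^2},\qquad N=\Theta(D^{c^2+3c+1}),\qquad k=O(D\log D).
\]
By Lemma~\ref{lem:size}, $G$ has $n=\Theta(D^g)$ vertices, where $g=c^3+3c^2+c+1$, and at most $nD^{2c^2}$ edges. Moreover $|\cL|\ge D^{2c^3}/2$, since $(1-1/(2T))^T\ge1/2$.

We have $B=O((D\log D)^c)$. So for large $D$, Lemma~\ref{lem:short} gives at least $D^{2c^3-c-2}$ edges for diameter $D$. Choose $c$ so that
\[
\frac{2c^2}{g}<\varepsilon\qquad\text{and}\qquad\frac{2c^3-c-2}{g}>2-\varepsilon ,
\]
and put $\eta=1/(g+1)$. For large $D$ we have $n^\eta\le D$, and the theorem follows.
\end{proof}

\section{Concluding remarks}

By Theorem~\ref{thm:main} and Lupanov's upper bound, the maximum of $\OR_2(A)/\OR(A)$ over nonzero $n\times n$ matrices lies between $n/2^{O((\log n)^{2/3}\log\log n)}$ and $O(n/\log n)$. We do not know whether it reaches $n/(\log n)^{O(1)}$.

Our proof does not give a nearly quadratic bound in depth three, or for shortcuts with adjacent Steiner vertices. Lemma~\ref{lem:main} limits the number of critical pairs served by a Steiner vertex in terms of its ancestors and descendants in $G$. Once Steiner vertices may be adjacent, a vertex of small degree can have many of both. It remains open whether every matrix with a network of size $O(n)$ has a network of constant depth and size $O(n^{2-\varepsilon})$, for some fixed $\varepsilon>0$.

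\end{document}
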